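# Tight Space-Approximation Tradeoff for Multi-Pass Streaming Vertex Cover and Bounded-Frequency Set Cover

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study streaming set cover when every element lies in at most $f$ of the $m$ sets. The case $f=2$ is vertex cover. If the sets have bounded size, the optimal value can be approximated within $f+\varepsilon$ using $O(1)$ passes and $O(\log m)$ space.

Our main result is that every constant ratio below $f$ requires $\Omega(m/p)$ space in $p$ passes. This holds for every $p$, on instances of total size $O(m)$, and on random arrival streams. For vertex cover with logarithmically many passes, earlier lower bounds stopped at $\sqrt m$ and used adversarial streams. More generally, every integrality gap of the set cover linear program yields such a lower bound, so the space complexity jumps from logarithmic to linear exactly at the integrality gap.

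We also give a single-pass $(1-\varepsilon)$-approximation for maximum $k$-coverage in $\widetilde O(m/\varepsilon^2)$ space for every $k$. This matches the lower bound of Assadi (PODS 2017).

## 1 Introduction

Set cover has two classical approximation guarantees. One is $\ln n$, where $n$ is the number of elements. The other is $f$, the maximum *frequency*, that is, the largest number of sets containing one element. Improving on $f$ in polynomial time is hard under the Unique Games Conjecture [KR08]. Recent work proves it NP-hard for $f\ge4$ [KM26] and for $f=2$ [OAI26].

The streaming model asks a different question: how much memory does an approximation need when computation is free? For general instances this is well understood. Assadi [A17] proved that a small approximation ratio $\alpha$ costs $\widetilde\Theta(mn^{1/\alpha})$ space, even with polylogarithmically many passes over a random order. Assadi and Sundaresan [AS26] determined the dependence on the number of passes for larger $\alpha$. In their hard instances each element lies in very many sets, so these results do not address the guarantee $f$.

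For bounded frequency and set size, the ratio $f+\varepsilon$ is achievable in logarithmic space by simulating a local algorithm [KMW06, PR07]. Below $f$, the picture has been incomplete even for graphs. Fei, Minzer and Wang [FMW25] observed that a $(2-\varepsilon)$-approximation of vertex cover needs polynomial space or polynomially many passes. Their strongest bound at the linear programming threshold of a general constraint satisfaction problem on $m$ variables is $\max\{\Omega(\sqrt m/p),\,m2^{-O(p)}\}$, in adversarial order [FMW26].

The square root is inherent to the usual hard instances, which are either bipartite or far from bipartite. Random walks distinguish these with polylogarithmically many passes and $\widetilde O(\sqrt m)$ space [GR99]. Linear bounds are known for other predicates, such as those supporting pairwise independence [FMW26], and for the ratio $7/6$ for vertex cover in the query model [BOT02]. This leaves the question that we answer here: *can a multi-pass algorithm beat the ratio $f$ in sublinear space?*

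### 1.1 Our Contributions

> **Result 1** (Main result, from Theorem 1). For all constants $f\ge2$ and $\varepsilon>0$, any $p$-pass $(f-\varepsilon)$-approximation of the optimal value of set cover with frequency at most $f$ requires $\Omega(m/p)$ space. This holds for sets of bounded size and on random arrival streams, whether the sets or the elements arrive. In particular, it holds for $(2-\varepsilon)$-approximate vertex cover on a randomly ordered stream of the edges of a simple, bounded-degree, $m$-vertex graph.

These instances can be stored in $O(m\log m)$ bits. With polylogarithmically many passes, beating $f$ therefore costs as much as storing the input, up to polylogarithmic factors.

The proof applies to any covering problem described by a finite hypergraph $H$, which we call its *shape* (Section 2). Let $\operatorname{gap}(H)$ be the integrality gap over instances of that shape.

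> **Result 2** (From Theorems 1 and 2). Fix $H$ and $\varepsilon>0$. On instances of shape $H$ with bounded set size, the ratio $\operatorname{gap}(H)+\varepsilon$ takes $O(1)$ passes and $O(\log m)$ space. For a sufficiently large constant set size, the ratio $\operatorname{gap}(H)-\varepsilon$ requires $\Omega(m/p)$ space, even in random order.

For example, the threshold for vertex cover in $f$-partite hypergraphs is exactly $f/2$, the integrality gap determined in [Lov75, AHK96].

We also close a gap that [A17] left for maximum $k$-coverage. That paper proves an $\widetilde\Omega(m/\varepsilon^2)$ lower bound for the ratio $1-\varepsilon$, already at $k=2$. The algorithms of [MV17, BEM17] use $\widetilde O\big((m/\varepsilon^2)\min\{k,1/\varepsilon\}\big)$ space.

> **Result 3** (Theorem 3). For every $k$, maximum $k$-coverage has a single-pass $(1-\varepsilon)$-approximation in $\widetilde O(m/\varepsilon^2)$ space.

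Our lower bounds are linear in $m$. They do not decide whether vertex cover in dense graphs can be approximated below 2 with $m\operatorname{polylog}m$ space and few passes.

### 1.2 Technical Overview

We start from a system of linear constraints of Tanner-code type [SS96], placed on a high-dimensional expander. Its right-hand side $y$ is either planted or uniform. A uniform $y$ is far from satisfiable, yet the two distributions agree on every small constant fraction of the coordinates.

We then turn $y$ into a covering instance of linear size. A set is a face of the expander together with random weights on the local assignments at each of its vertices. A global assignment selects one weight per vertex, and their sum is a complex number. The argument of this number rounds a fractional cover of $H$, which gives a small cover in the planted case.

Conversely, the sets omitted by a cover define Lipschitz functions. If one of them has noticeable variance, its gradient singles out a few local assignments. These depend on the whole face, so a priori they need not be globally consistent. The key step shows that they change little when one vertex of the face is replaced. Small-set *vertex* expansion then forces short lists that depend on a single vertex, and such lists do not exist for a uniform $y$.

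Finally, we pass to random arrival streams. Cutting the stream into blocks gives players whose views of $y$ overlap. We erase each stream item independently with small probability, which barely changes the optimum. The probability of a transcript becomes a product of functions with exponentially decaying Fourier tails. We truncate these factors at rapidly increasing degrees, and bounded independence finishes the proof.

Several ideas come from earlier work. We recall from the NP-hardness proof [OAI26] the use of sums of random label weights under the supremum norm, and of decoding from the gradient of a Lipschitz function. We use no statement from that proof. The passage from integrality gaps to hardness parallels [KMTV11], and high-dimensional expanders keep reductions short in [BMVY25]. Combining bounded independence with noise is due to [HLV18] (see also [FK18]), and the view of a random stream as a random partition follows [CCM08].

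## 2 Preliminaries

**Instances.** A set cover instance is a hypergraph whose vertices are the sets and whose edges are the elements. We write $\operatorname{opt}$ and $\operatorname{lp}$ for its minimum integral and fractional cover sizes. An $\alpha$-approximation outputs a number in $[\operatorname{opt},\alpha\cdot\operatorname{opt}]$.

Let $H=(B,E)$ be a finite hypergraph with at least one edge and no empty edge. An instance has *shape $H$* if its sets can be split into classes indexed by $B$ so that:

- each element lies in at most one set of each class;
- the classes containing an element form a nonempty subset of an edge of $H$.

Let $\operatorname{gap}(H)$ be the supremum of $\operatorname{opt}/\operatorname{lp}$ over instances of shape $H$.

**Streams.** In the *set-arrival* model, each set arrives with the list of its elements. In the *element-arrival* model, each element arrives with the list of sets containing it. For $f=2$ the latter is the usual graph stream. A random arrival stream uses one uniformly random order for all passes. Success probabilities are over the order and the algorithm's coins.

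**Gaussians.** We identify $\mathbb C$ with $\mathbb R^2$ and use the standard Gaussian measure. For $\rho^2+\zeta^2=1$ and a Lipschitz function $F$, let $TF(g)=\mathbb E_\xi F(\rho g+\zeta\xi)$. Then

$$\operatorname{Var}F\le \mathbb E\|\nabla TF\|^2+\zeta^2\,\mathbb E\|\nabla F\|^2,\qquad \nabla TF(g)=\frac{\rho}{\zeta}\,\mathbb E_\xi\big[\xi\,F(\rho g+\zeta\xi)\big].\tag{1}$$

The inequality follows from the Hermite expansion, since $1\le i\rho^{2i}+i\zeta^2$ for $i\ge1$. The identity is integration by parts. We also use Bessel's inequality $\|\mathbb E[\xi h(\xi)]\|\le\|h\|_2$.

**Concentration bounds.** We use the moment form of Bernstein's inequality (cf. [SSS95]).

**Proposition 2.1.** *There is an absolute constant $C_0$ with the following property. Let $\tau$ be even, and let $Y$ be a sum of $\tau$-wise independent variables, each at most $M$ in absolute value, with total variance at most $V$. Then $|Y-\mathbb EY|\le C_0(\sqrt{\tau V}+\tau M)$ with probability at least $1-2^{-\tau}$.*

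### 2.1 High-Dimensional Expanders

A *$d$-partite complex* is a set $X\subseteq X_1\times\dots\times X_d$ of *faces* $\phi=(x_1,\dots,x_d)$, with the uniform distribution. The *star* $\operatorname{St}(x)$ is the set of faces containing the vertex $x$. Two faces are adjacent if they differ in one coordinate, and $\operatorname{dist}_X$ is the resulting path distance.

**Proposition 2.2** ([KO18]; see [HS19]). *For all $d\ge3$ and $\lambda>0$, there are a constant $\Delta$ and an infinite sequence of $d$-partite complexes, with consecutive sizes within a constant factor, such that every star has exactly $\Delta$ faces and the weighted 1-skeleton of every link has second eigenvalue at most $\lambda/d$.*

These complexes are $\lambda$-product in the sense of [GLL22]: after fixing any coordinates, any two other coordinates $j\ne j'$ satisfy

$$\operatorname{Var}\big(\mathbb E[h(x_j)\mid x_{j'}]\big)\le\lambda^2\operatorname{Var}h(x_j)\quad\text{for all }h.\tag{2}$$

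To see this, suppose $r$ coordinates remain, and let $h(x_j)$ and $h'(x_{j'})$ have mean zero and variance one. The function equal to $h$ on level $j$, to $h'$ on level $j'$, and to zero elsewhere has Rayleigh quotient $\mathbb E[hh']/(r-1)$. Hence $\mathbb E[hh']\le\lambda$.

For an integer $Q$, let $\Omega=X\times(\mathbb C^Q)^d$. A point is $v=(\phi,g)$, with $\phi$ uniform and $g$ Gaussian. Its *position $j$* is the pair $(x_j,g_j)$. For a vertex $u$, let $\mu_u$ be the conditional measure on $\Omega_u=\operatorname{St}(u)\times(\mathbb C^Q)^d$. The next lemma is proved in Appendix A.

**Lemma 2.3.** *For all $d$ and $K\ge1$ there is $\alpha=\alpha(d,K)>0$ such that the following holds whenever $\lambda\le\alpha$. Let $A\subseteq A^+\subseteq\Omega_u$ be measurable, and suppose $A^+$ contains every point of $\Omega_u$ that differs from a point of $A$ in one position. If $\mu_u(A)\le\alpha$, then $\mu_u(A^+)\ge K\mu_u(A)$.*

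## 3 The Space-Approximation Tradeoff for Set Cover

**Theorem 1.** *For every $H$ and $\varepsilon\in(0,1)$ there are constants $c,D>0$ and infinitely many $N$, with consecutive values within a constant factor, for which the following holds in both arrival models. Consider instances of shape $H$ with $N$ sets per class and set size at most $D$. Suppose a $p$-pass, $s$-space algorithm distinguishes*

$$\operatorname{opt}\le(\operatorname{lp}(H)+\varepsilon)N\qquad\text{from}\qquad\operatorname{opt}\ge(\operatorname{opt}(H)-\varepsilon)N$$

*with probability $2/3$ on random arrival streams. Then $ps\ge cN$. In the element-arrival model, the hard instances have no repeated edges, and are $f$-uniform if $H$ is.*

**Theorem 2.** *For every $H$, $D$ and $\varepsilon>0$, instances of shape $H$ with set size at most $D$ admit a $(\operatorname{gap}(H)+\varepsilon)$-approximation in $O(1)$ passes and $O(\log m)$ space, in both models and in any order.*

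For Result 1, take the complete $f$-uniform hypergraph on $h$ vertices, with $h$ large. It has $\operatorname{lp}=h/f$ and $\operatorname{opt}=h-f+1$. For the lower bound in Result 2, apply Theorem 1 to an instance $H'$ of shape $H$ whose gap is close to $\operatorname{gap}(H)$. Instances of shape $H'$ also have shape $H$. Padding with empty sets gives every large $m$.

Section 3.1 defines the hard distribution and Section 3.2 computes its optimal value. Section 3.3 proves a general lower bound for random arrival streams. Sections 3.4 and 3.5 prove the two theorems.

**Parameters.** Let $\psi(\xi)=\xi/\max\{1,|\xi|\}$ be the projection onto the unit disk. It is 1-Lipschitz and commutes with rotations. We choose constants in the following order.

1. Set $\varepsilon_0=\varepsilon/(4|B|)$ and $\nu=\varepsilon_0^3/|B|^2$.
2. By the central limit theorem, choose $\gamma\in(0,1)$ so that, for all large $d$ and independent Gaussians $\xi_j$,
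$$\Pr\Big[\big|\operatorname{Re}\textstyle\sum_{j\le d}\psi(\xi_j)\big|\le2\gamma\sqrt d\Big]\le\varepsilon_0/2.\tag{3}$$
3. Set $\eta=\gamma^2\nu/4$, $\zeta=\sqrt\eta$, $\theta=\gamma\nu/8$ and $K=16/(\gamma^3\theta\nu)$.
4. Choose $d$ so that (3) holds and $t:=\gamma\sqrt d\ge8/(\zeta\theta)$.
5. Set $\alpha=\alpha(d,K)$, $\ell=\lceil1/(\gamma\theta\alpha)\rceil$ and $\lambda=\min\{\alpha,\eta/(8\ell)\}$.
6. Take $X$ and $\Delta$ from Proposition 2.2. Set $\kappa=\lfloor2\lambda\Delta\rfloor$ and choose a prime $q\ge\max\{\Delta,4^{2/\eta}\ell^4\}$.

Only $X$ grows. Each of its levels has $L=|X|/\Delta$ vertices.

### 3.1 A Hard Input Distribution

An *assignment* is a vector $z\in\mathbb F_q^X$. Let $U=X_1\cup X_2$ and $\Sigma=\mathbb F_q^{\Delta-\kappa}$. For $u\in U$, let $M_u:\mathbb F_q^{\operatorname{St}(u)}\to\Sigma$ be a full-rank parity-check matrix of a Reed–Solomon code of dimension $\kappa$. Every nonzero vector in its row space has at least $\kappa+1$ nonzero entries. A vector $y\in\Sigma^U$ specifies, for each $u$, the constraint $M_u(z|_{\operatorname{St}(u)})=y_u$.

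> **Distributions on $y$.**
> - $\mathcal D_{\mathsf Y}$: choose $z$ uniformly and set $y_u=M_u(z|_{\operatorname{St}(u)})$ for all $u\in U$.
> - $\mathcal D_{\mathsf N}$: choose $y\in\Sigma^U$ uniformly.

**Lemma 3.1.** *Under $\mathcal D_{\mathsf Y}$, any set of at most $\lambda L$ coordinates of $y$ is uniformly distributed.*

*Proof.* Otherwise the corresponding rows are linearly dependent. So there are $A_1\subseteq X_1$ and $A_2\subseteq X_2$ of total size $0<a\le\lambda L$, and nonzero vectors $\chi_u$ in the row spaces for $u\in A_1\cup A_2$, that sum to zero.

Stars on one level are disjoint. Hence every face in the support of some $\chi_u$ meets both $A_1$ and $A_2$, and there are at least $(\kappa+1)a/2>\lambda\Delta a$ such faces. By (2), however, their number is at most

$$\Delta\Big(|A_1||A_2|/L+\lambda\sqrt{|A_1||A_2|}\Big)\le\lambda\Delta a.\qquad∎$$

A *list system* gives each $u\in U$ a list $\mathcal L(u)$ of at most $\ell$ solutions of $M_u\sigma=y_u$. A face $\phi$ is *agreeing* if $\sigma(\phi)=\sigma'(\phi)$ for some $\sigma\in\mathcal L(x_1)$ and $\sigma'\in\mathcal L(x_2)$. We call $y$ *sound* if every list system has at most $\eta|X|$ agreeing faces.

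**Lemma 3.2.** *Under $\mathcal D_{\mathsf N}$, $y$ is sound with probability at least $1-2^{-|X|}$.*

*Proof.* Write $y_u=M_u\omega_u$ with independent uniform vectors $\omega_u$. Every list system is contained in one obtained by shifting $\ell$ codewords by $\omega_u$ at each $u$. There are at most $q^{2\kappa\ell L}\le q^{\eta|X|/2}$ choices of these codewords.

Fix a choice. The face $\phi$ is agreeing exactly when $\omega_{x_1}(\phi)-\omega_{x_2}(\phi)$ lies in a fixed set of size at most $\ell^2$. These events are independent across faces. The failure probability is therefore at most

$$q^{\eta|X|/2}\,2^{|X|}\,(\ell^2/q)^{\eta|X|}\le2^{-|X|}.\qquad∎$$

**Labels and distances.** For a vertex $x$, let $\Gamma(x)$ be the union of $\operatorname{St}(x_1)\cup\operatorname{St}(x_2)$ over all faces $(x_1,\dots,x_d)$ containing $x$. A *label* of $x$ is a vector $a\in\mathbb F_q^{\Gamma(x)}$. It is *valid* if it satisfies the constraints of all these stars.

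Put $Q=q^{2\Delta^2}$ and identify the labels of each vertex with distinct indices in $[Q]$. A point $v=(\phi,g)\in\Omega$ then gives a weight $g_{j,a}$ to each label $a$ of $x_j$. Define

$$S_v(z)=\sum_{j:\ z|_{\Gamma(x_j)}\text{ valid}}\psi\big(g_{j,\,z|_{\Gamma(x_j)}}\big),\qquad \operatorname{dist}(v,v')=\operatorname{dist}_X(\phi,\phi')+\max_{z\in\mathbb F_q^X}|S_v(z)-S_{v'}(z)|.$$

This is a pseudometric. For a unit complex number $r$, write $rv=(\phi,rg)$. Then $S_{rv}=rS_v$, so this map preserves both measure and distance.

**Cells.** Using a fine polar grid, split $\mathbb C$ into finitely many regions of equal Gaussian measure, on each of which $\psi$ varies by at most $1/d$. A *cell* consists of a face and one region for each of the $dQ$ weights. The cells partition $\Omega$ into $N=\Theta(|X|)$ parts of equal measure and diameter at most 1.

Fix a point $v_P$ in each cell $P$. Let $\operatorname{Ball}(v)$ be the set of cells containing a point within distance $t+1$ of $v$. It is nonempty, and its size is at most a constant $R_0$.

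**Sectors.** Let $(w_b)_{b\in B}$ be an optimal fractional cover of $H$. Let $W_b\subseteq\mathbb C$ be a closed sector at the origin with angle $2\pi w_b$. For each $e\in E$, fix a *leader* $b_e\in e$. Since $\sum_{b\in e}w_b\ge1$, there are unit numbers $r_{e,b}$, with $r_{e,b_e}=1$, such that

$$\text{for every }S\in\mathbb C,\text{ some }b\in e\text{ has }r_{e,b}S\in W_b.\tag{4}$$

> **The instance $G(y)$.**
> - There is a set $(b,P)$ for every $b\in B$ and every cell $P$.
> - For every $e\in E$, every cell $P$, and every choice of $P_b\in\operatorname{Ball}(r_{e,b}v_P)$ for $b\in e\setminus\{b_e\}$, there is an element. It lies in its *leader set* $(b_e,P)$ and in the sets $(b,P_b)$.

### 3.2 The Optimal Value of the Instances

For $A\subseteq\Omega$, define $F_A(v)=\max\{0,\,1-\operatorname{dist}(v,A)/t\}$, with $F_\emptyset=0$. The following lemma is the core of the argument.

**Lemma 3.3.** *If $y$ is sound, then $\mathbb E_\phi\operatorname{Var}_gF_A(\phi,g)\le\nu$ for every $A\subseteq\Omega$.*

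*Proof.* Write $F=F_A$. It depends only on the face and on the weights of valid labels. The definition of the distance gives two more properties.

- **(a)** If $v$ and $v'$ differ in one position, then $|F(v)-F(v')|\le3/t$.
- **(b)** For every perturbation $h$ of the weights,
$$|F(\phi,g+h)-F(\phi,g)|\le\frac1t\max_z\sum_j\big|h_{j,\,z|_{\Gamma(x_j)}}\big|.$$

Apply $T$ to the weights, with our $\zeta$ and $\rho=\sqrt{1-\zeta^2}$. The function $TF$ also satisfies (b) and ignores invalid labels. By (b), the gradients of $F$ and $TF$ have norm at most $\sqrt d/t=1/\gamma$, and their restrictions to one position have norm at most $1/t$. So (1) gives

$$\mathbb E_\phi\operatorname{Var}_gF\le\nu/4+\mathbb E\|\nabla TF\|^2.\tag{5}$$

Let $u\in U$ and $v=(\phi,g)\in\Omega_u$. Every label at every position of $\phi$ assigns values to all of $\operatorname{St}(u)$. Partition the coordinates $(j,a)$ with $a$ valid into classes according to $\sigma=a|_{\operatorname{St}(u)}$. Let $\Psi_{u,\sigma}(v)$ be the Euclidean norm of $\nabla TF(v)$ on class $\sigma$.

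**Claim 3.4.** *$\sum_\sigma\Psi_{u,\sigma}(v)\le1/\gamma$.*

*Proof.* On each class where the gradient is nonzero, let $h$ be the unit vector along the gradient, and let $h=0$ elsewhere. The derivative of $TF$ in direction $h$ is $\sum_\sigma\Psi_{u,\sigma}(v)$. For any $z$, the valid coordinates among $(j,z|_{\Gamma(x_j)})$ all lie in the single class $z|_{\operatorname{St}(u)}$. By Cauchy–Schwarz, the sum in (b) is at most $\sqrt d$. So the derivative is at most $\sqrt d/t$. ∎

**Claim 3.5.** *If $v,v'\in\Omega_u$ differ in one position, then $|\Psi_{u,\sigma}(v)-\Psi_{u,\sigma}(v')|\le\theta/2$.*

*Proof.* Call the position $j$. Outside it, the two points have the same coordinates and the same classes. By (1), the difference of the two gradients outside position $j$ is

$$\frac\rho\zeta\,\mathbb E\Big[\xi_{-j}\big(F(\phi,\rho g+\zeta\xi)-F(\phi',\rho g'+\zeta\xi)\big)\Big].$$

The two arguments of $F$ differ only in position $j$. By (a) and Bessel's inequality, this vector has norm at most $3/(\zeta t)$. Including position $j$ increases each $\Psi$ by an amount in $[0,1/t]$. The difference is thus at most $4/(\zeta t)\le\theta/2$. ∎

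Define

$$\mathcal L(u)=\{\sigma:\mu_u(\Psi_{u,\sigma}\ge\theta)>\alpha\}.$$

Each member satisfies the constraint of $u$, because it is the restriction of a valid label. Claim 3.4 gives $|\mathcal L(u)|\le1/(\gamma\theta\alpha)\le\ell$. So these lists form a list system.

For $\sigma\notin\mathcal L(u)$, Claim 3.5 and Lemma 2.3 give

$$\mu_u(\Psi_{u,\sigma}\ge\theta)\le K^{-1}\mu_u(\Psi_{u,\sigma}\ge\theta/2).$$

By Claim 3.4, the probabilities on the right sum over $\sigma$ to at most $2/(\gamma\theta)$. Splitting according to whether $\Psi_{u,\sigma}<\theta$, and using Claim 3.4 again, we obtain

$$\mathbb E_{\mu_u}\sum_{\sigma\notin\mathcal L(u)}\Psi_{u,\sigma}^2\le\frac\theta\gamma+\frac1{\gamma^2}\cdot\frac2{K\gamma\theta}=\frac\nu4.\tag{6}$$

Now suppose $\phi$ is not agreeing. Then no valid label $a$ at any position has both $a|_{\operatorname{St}(x_1)}\in\mathcal L(x_1)$ and $a|_{\operatorname{St}(x_2)}\in\mathcal L(x_2)$, since both restrictions take the value $a(\phi)$ at $\phi$. Hence at every point

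$$\|\nabla TF\|^2\le\frac{\mathbf 1[\phi\text{ is agreeing}]}{\gamma^2}+\sum_{i=1}^2\ \sum_{\sigma\notin\mathcal L(x_i)}\Psi_{x_i,\sigma}^2.$$

By soundness and (6), the expectation is at most $\eta/\gamma^2+\nu/2=3\nu/4$. Together with (5), this proves the lemma. ∎

**Lemma 3.6.** *If $y$ is in the support of $\mathcal D_{\mathsf Y}$, then $\operatorname{opt}(G(y))\le(\operatorname{lp}(H)+\varepsilon/2)N$. If $y$ is sound, then $\operatorname{opt}(G(y))\ge(\operatorname{opt}(H)-\varepsilon/2)N$.*

*Proof.* Let $z$ satisfy all constraints. Choose the set $(b,P)$ whenever $S_{v_P}(z)$ is within distance $t+2$ of $W_b$.

Consider an element defined by $e$, $P$ and $(P_b)$. By (4), some $b\in e$ has $S_{r_{e,b}v_P}(z)\in W_b$. If $b=b_e$, the leader set is chosen. Otherwise $\operatorname{dist}(v_{P_b},r_{e,b}v_P)\le t+2$, so $(b,P_b)$ is chosen. Thus we have a cover.

All restrictions of $z$ are valid, so $S_v(z)$ is distributed as $\sum_{j\le d}\psi(\xi_j)$. This distribution is rotation invariant. At each point $v$ of a chosen cell, $S_v(z)$ is within $t+3\le2t$ of $W_b$. It therefore lies in $W_b$ or within $2t$ of one of its two boundary lines. By (3), at most $(w_b+\varepsilon_0)N$ sets of class $b$ are chosen. Summing over $b$ proves the first statement.

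Now let $y$ be sound and fix a cover. Let $A_b$ be the union of the cells $P$ for which $(b,P)$ is not in the cover, and write $F_b=F_{A_b}$. Call a face $\phi$ *good* if $\operatorname{Var}_gF_b(\phi,g)\le\varepsilon_0^2/|B|$ for all $b$. By Lemma 3.3 and Markov's inequality, at least a $1-\varepsilon_0$ fraction of the faces are good.

Fix a good face, and call $b$ *free* if $\Pr_g[(\phi,g)\in A_b]\ge\varepsilon_0$. We have $F_b=1$ on $A_b$ and $\operatorname{Var}F_b\ge\Pr[F_b=1]\Pr[F_b=0]$. So every free $b$ satisfies $\Pr_g[F_b=0]\le\varepsilon_0/|B|$.

Suppose all vertices of some edge $e$ are free. By a union bound, some $v=(\phi,g)\in A_{b_e}$ has $F_b(r_{e,b}v)>0$ for all $b\in e\setminus\{b_e\}$. Let $P$ be the cell of $v$. For each such $b$, some point of $A_b$ is within $t$ of $r_{e,b}v$, hence within $t+1$ of $r_{e,b}v_P$. The cells of these points define an uncovered element, a contradiction.

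The non-free vertices therefore cover $H$. So the cover contains at least $(1-\varepsilon_0)\operatorname{opt}(H)N/|X|$ sets over each good face. Its size is at least $(1-\varepsilon_0)^2\operatorname{opt}(H)N\ge(\operatorname{opt}(H)-\varepsilon/2)N$. ∎

### 3.3 The Lower Bound for Random Arrival Streams

We consider streams generated locally from a vector $y\in\Sigma^\Lambda$. There is a fixed finite collection of *items*. Each item *reads* at most $R$ coordinates, and each coordinate is read by at most $R$ items. An item produces a token determined by the coordinates it reads. Independently with probability $\delta$, it is *erased* and instead produces a default token that does not depend on $y$. Tokens may be empty. The nonempty tokens are streamed in uniformly random order.

**Lemma 3.7.** *For every finite abelian group $\Sigma$, every $R\ge1$ and all $\beta,\delta\in(0,1)$, there is $c>0$ with the following property. Let $\mathcal Y$ be a distribution on $\Sigma^\Lambda$ under which any set of at most $\beta\Lambda$ coordinates is uniform. If $ps\le c\Lambda$, then the acceptance probabilities of a $p$-pass, $s$-space algorithm for $y\sim\mathcal Y$ and for uniform $y$ differ by $o(1)$ as $\Lambda\to\infty$.*

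*Proof.* Put $J=\lceil2R^2/\beta\rceil$. Generate the order by sending each item to an independent uniform block in $[J]$, and then ordering each block randomly.

At most $R\Lambda$ items read any coordinate. By a Chernoff bound, with probability $1-o(1)$ each block receives at most $2R\Lambda/J$ of them, and so reads at most $\beta\Lambda$ coordinates. Fix such blocks, their internal orders, and the algorithm's coins.

A *transcript* lists the memory state at the end of each block in each pass. There are at most $2^{Jps}$ transcripts, and the transcript determines the output. Fix one. It occurs exactly when every block, in every pass, takes the recorded starting state to the recorded ending state. Erasures are independent across blocks, so

$$\Pr[\text{transcript}\mid y]=\prod_{j=1}^Jg_j(y),\qquad g_j=\mathbb E_\pi\,h_{j,\pi}.$$

Here $\pi$ is the erasure pattern of block $j$. The Boolean function $h_{j,\pi}$ depends only on coordinates read by the unerased items of that block.

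We first bound the Fourier tail of $g_j$ under the uniform measure. The degree of a character $\chi$ is the size of its support. If this exceeds $a\Lambda$, we can greedily select at least $a\Lambda/R^2$ support coordinates, no two read by the same item. For each of them, independently, all items of the block that read it are erased with probability at least $\delta^R$. If this happens for any of them, then $\widehat h_{j,\pi}(\chi)=0$. Cauchy–Schwarz gives

$$|\widehat g_j(\chi)|^2\le(1-\delta^R)^{a\Lambda/R^2}\,\mathbb E_\pi|\widehat h_{j,\pi}(\chi)|^2.$$

Let $\bar g_j$ be the truncation of $g_j$ to degree at most $a_j\Lambda$, for a constant $a_j\le1/2$ chosen below. By Parseval's identity, there is $c_0=c_0(R,\delta)>0$ with

$$\mathbb E|g_j-\bar g_j|\le2^{-c_0a_j\Lambda}.\tag{7}$$

Both functions depend only on the at most $\beta\Lambda$ coordinates read by block $j$. Hence **(7) also holds under $\mathcal Y$**.

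All Fourier coefficients of $g_j$ have modulus at most 1. Counting characters gives $\|\bar g_j\|_\infty\le2^{\varphi(a_j)\Lambda}$, where $\varphi(a)$ is the binary entropy of $a$ plus $a\log_2|\Sigma|$. The function $\varphi$ is increasing on $[0,1/2]$ and tends to 0 at 0.

Set $a_J=\beta/J$. Going downward, choose $0<a_{j-1}\le a_j$ with $J\varphi(a_{j-1})\le c_0a_j/2$. In the identity

$$\prod_jg_j-\prod_j\bar g_j=\sum_j\bar g_1\cdots\bar g_{j-1}\,(g_j-\bar g_j)\,g_{j+1}\cdots g_J,$$

the $j$-th term has expected absolute value at most $2^{c_0a_j\Lambda/2}\cdot2^{-c_0a_j\Lambda}\le2^{-c_0a_1\Lambda/2}$ under either distribution.

The product $\prod_j\bar g_j$ has degree at most $\beta\Lambda$, so it has the same expectation under both distributions. The two probabilities of the transcript thus differ by at most $2J\,2^{-c_0a_1\Lambda/2}$. Summing over transcripts proves the lemma with $c=c_0a_1/(4J)$. ∎

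### 3.4 Proof of Theorem 1

The set $\operatorname{Ball}(r_{e,b}v_P)$ depends only on the validity of labels at faces within distance $t+1$ of the face of $P$. Since $X$ has bounded degree, it depends on $O(1)$ coordinates of $y$. Conversely, each coordinate affects $O(1)$ of these balls. We use this to present $G(y)$ in the form of Section 3.3.

**Element arrival.** There is an item for each $e\in E$ and each tuple of cells $(P_b)_{b\in e}$ whose faces are within distance $t+1$ of the face of $P_{b_e}$. Its token is the corresponding element if that element belongs to $G(y)$, and is empty otherwise. The default token is empty. Distinct items give distinct edges. Each erasure lowers the optimum by at most one and cannot raise it.

**Set arrival.** We use a universe that does not depend on $y$. Its elements are the tuples $(e,P,(i_b)_{b\in e\setminus\{b_e\}})$ with $i_b\in[R_0]$. Such an element lies in its leader set $(b_e,P)$. For $b\ne b_e$, it also lies in $(b,P_b)$, where $P_b$ is the $i_b$-th cell of $\operatorname{Ball}(r_{e,b}v_P)$, counted cyclically in a fixed order. This is $G(y)$ with some elements repeated, so the optimum is the same.

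The items are the sets, and a token lists the name and elements of a set. The default token lists the name and only the elements of which the set is the leader, which does not depend on $y$. After erasures, every element still lies in its leader set, so the instance has shape $H$. All set sizes are at most a constant $D$. An erasure cannot lower the optimum. It raises the optimum by at most $D$, since we may add the leaders of the lost elements.

**Conclusion.** In both models there are $\Theta(N)$ items, and the locality conditions hold with a constant $R$. Choose a small constant $\delta$ so that, with probability $1-o(1)$, erasures change the optimum by at most $\varepsilon N/2$.

By Lemmas 3.2 and 3.6, the algorithm then distinguishes $\mathcal D_{\mathsf Y}$ from $\mathcal D_{\mathsf N}$ with advantage $1/3-o(1)$. By Lemma 3.1, we may apply Lemma 3.7 with $\Lambda=2L$ and $\beta=\lambda/2$. It gives $ps=\Omega(L)=\Omega(N)$. ∎

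### 3.5 An Algorithm at the Integrality Gap

Theorem 2 follows from the standard simulation of local algorithms [PR07]. We include the argument to complete the tradeoff.

*Proof of Theorem 2.* The frequency is at most $f=|B|$. For constants $f$, $D$ and $\varepsilon$, the deterministic algorithm of [KMW06] computes a fractional cover $x$ of value at most $(1+\varepsilon)\operatorname{lp}$. Each $x_S$ is determined by a constant-radius neighborhood of $S$ in the incidence graph, and we may assume $x_S\le1$.

In the first pass, count the number $M$ of set–element incidences and sample $O(1)$ of them uniformly. Explore their neighborhoods, one step per pass.

For a sampled incidence at $S$, the variable $Mx_S/|S|$ lies in $[0,M]$. Its mean lies between $\operatorname{lp}$ and $(1+\varepsilon)\operatorname{lp}$, and $\operatorname{lp}\ge M/(fD)$. A constant number of samples therefore estimates $\operatorname{lp}$ within $1\pm O(\varepsilon)$ with probability $2/3$. Multiply the estimate by $(1+O(\varepsilon))\operatorname{gap}(H)$ and rescale $\varepsilon$. ∎

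## 4 The Space-Approximation Tradeoff for Maximum Coverage

Let $\mathrm{OPT}\ge1$ be the largest number of elements covered by $k\le m$ sets. All other notation in this section is local to it.

**Theorem 3.** *There is a single-pass algorithm with $\widetilde O(m/\varepsilon^2)$ space that, with probability $3/4$, estimates $\mathrm{OPT}$ within $1\pm\varepsilon$ and outputs $k$ sets covering at least $(1-\varepsilon)\mathrm{OPT}$ elements. The set–element incidences may arrive one at a time in any order.*

As in [MV17, BEM17], we sample elements. As in [BEM17], we use random sets to handle frequent elements. The new step is to sample frequent elements at a lower rate. The extra variance is harmless because an optimal solution cannot leave many of them uncovered.

Assume $\varepsilon\le1/30$, and ignore elements that lie in no set. Let $d_e$ be the frequency of $e$, and put

$$r=\lfloor\varepsilon k\rfloor,\qquad \lambda_e=kd_e/m\le k,\qquad w_e=(1-d_e/m)^r.$$

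Thus $w_e$ is the probability that $r$ independent random sets miss $e$. Either $k<1/\varepsilon$, or $w_e\le\exp(-\varepsilon\lambda_e/2)$. In both cases,

$$w_e\lambda_e\le1/\varepsilon\qquad\text{and}\qquad w_e\lambda_e^2\le3/\varepsilon^2.\tag{8}$$

For a collection $S$ of $k$ sets, define

$$F(S)=\sum_{e\text{ covered by }S}w_e,\qquad W(S)=\sum_{e\text{ not covered by }S}w_e\lambda_e.$$

Let $S^*$ maximize $F$, and let $A=\sum_e(1-w_e)+F(S^*)$. This is the expected coverage of $S^*$ together with $r$ random sets. By the choice of $S^*$, we have $\mathrm{OPT}\le A\le(1+\varepsilon)\mathrm{OPT}$.

**Claim 4.1.** *For any nonnegative weights in place of $w_e$, a maximizer $S$ of $F$ satisfies $W(S)\le F(S)$.*

*Proof.* Removing some member of $S$ loses at most $F(S)/k$. By optimality, adding any set to $S$ therefore gains at most $F(S)/k$. The quantity $W(S)$ is $k$ times the average gain. ∎

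Let $\tau=2k\lceil\log_2(mn)\rceil+20$, and let $C$ be a large constant.

> **Algorithm, for a guess $v$.**
> 1. Put $\beta=\varepsilon^2v/(C\tau)$ and $q(d)=\min\{1,\,1/(\beta\max\{1,kd/m\})\}$. Choose a $\tau$-wise independent hash function $h$ from elements to $(0,1]$.
> 2. For each element with $h(e)\le q(1)$, store its incidences as they arrive. If their number $d$ ever satisfies $h(e)>q(d)$, delete them and mark $e$ as discarded.
> 3. At the end, give each retained element the multiplier $1/q(d_e)$. Let $\widehat F$ and $\widehat W$ be the resulting estimates of $F$ and $W$.
> 4. Find a maximizer $\widehat S$ of $\widehat F$. Put $\widehat A=\widehat F(\widehat S)+\sum_{e\text{ retained}}(1-w_e)/q(d_e)$.

We take hash values in a grid of polynomial size and round each $q(d)$ up to the grid. This at most doubles the probabilities. The hash function takes $\widetilde O(k)$ bits.

**Lemma 4.2.** *If $v\ge\mathrm{OPT}$, the expected peak space is $\widetilde O(m/\varepsilon^2)$. With failure probability $O(1/(C\log(mn)))+3m^k2^{-\tau}$, we have $F(\widehat S)\ge F(S^*)-\varepsilon v$ and $|\widehat A-\mathrm{OPT}|\le3\varepsilon v$.*

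*Proof.* The expected maximum length of the list of $e$ is

$$\sum_{d\le d_e}q(d)\le\frac{2m(1+\ln m)}{\beta k}\min\{1,\lambda_e\}.$$

This also pays for its mark. A choice of $k$ independent random sets covers $e$ with probability at least $\frac12\min\{1,\lambda_e\}$. Hence $\sum_e\min\{1,\lambda_e\}\le2\,\mathrm{OPT}\le2v$, and the space bound follows.

An element is retained exactly when $h(e)\le q(d_e)$. Elements with $q(d_e)=1$ contribute no error. The others have multiplier at most $\beta\max\{1,\lambda_e\}$. Using (8) and Proposition 2.1, the following hold for all $S$, except with probability $3m^k2^{-\tau}$.

1. $\widehat F(S)\le2v$. Here we take $M=\beta/\varepsilon$ and $V=Mv$.
2. If $W(S)>4v$, then $\widehat W(S)\ge W(S)/2>2v$. Here $M=3\beta/\varepsilon^2$ and $V=M\,W(S)$.
3. If $W(S)\le4v$, then $\widehat F(S)-\widehat F(S^*)$ is within $\varepsilon v$ of $F(S)-F(S^*)$.

For the third statement, only elements covered by exactly one of $S$ and $S^*$ contribute. We take $M=\beta/\varepsilon$. By Claim 4.1, the total variance is at most

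$$\beta\big(F(S)+F(S^*)+W(S)+W(S^*)\big)\le7\beta v.$$

Claim 4.1 for the sampled weights gives $\widehat W(\widehat S)\le\widehat F(\widehat S)\le2v$. By the second statement, $W(\widehat S)\le4v$. The third then gives

$$0\le\widehat F(\widehat S)-\widehat F(S^*)\le F(\widehat S)-F(S^*)+\varepsilon v\le\varepsilon v.$$

In particular, $F(\widehat S)\ge F(S^*)-\varepsilon v$.

Replacing $\widehat S$ by $S^*$ changes $\widehat A$ by at most $\varepsilon v$. It yields an unbiased estimate of $A$ with variance at most $\beta kA\le\varepsilon^2v^2/(C\log_2(mn))$. Chebyshev's inequality and $|A-\mathrm{OPT}|\le\varepsilon v$ finish the proof. ∎

*Proof of Theorem 3.* Run the algorithm in parallel for all powers of two $v<2n$. Abort any run that exceeds the space bound of Lemma 4.2 by a factor $C\log(mn)$. For large $C$, with probability at least $9/10$, all runs with $v\ge\mathrm{OPT}$ finish and satisfy the lemma.

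Choose the largest completed guess with $\widehat A\ge v/4$. The guess in $[\mathrm{OPT},2\,\mathrm{OPT})$ passes this test, and no guess $v\ge8\,\mathrm{OPT}$ does. So the chosen $v$ lies in $[\mathrm{OPT},8\,\mathrm{OPT})$, and $\widehat A=(1\pm24\varepsilon)\mathrm{OPT}$.

Append $r$ random sets to $\widehat S$ and output a uniformly random $k$ of these $k+r$ sets. The expected coverage is at least

$$\frac{k}{k+r}(A-\varepsilon v)\ge(1-9\varepsilon)\mathrm{OPT}.$$

By Markov's inequality applied to the shortfall, the coverage is at least $(1-90\varepsilon)\mathrm{OPT}$ with probability $9/10$. Rescaling $\varepsilon$ completes the proof. ∎

## A Proof of Lemma 2.3

All expectations and norms are under $\mu_u$. Let $E_j$ be the conditional expectation given all positions except $j$. We first show that one sweep through the positions nearly averages any function:

$$\|E_d\cdots E_1-\mathbb E\|_{2\to2}\le d^{3/2}\lambda.\tag{9}$$

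The weights are independent of the face and of each other, and the sweep averages all of them. It therefore suffices to prove (9) for functions of the face.

Let $P_j$ be the conditional expectation given $x_{>j}$, so that $P_0$ is the identity and $P_d=\mathbb E$. For a function $h$ of $x_{\ge j}$, consider the martingale

$$h_i=\mathbb E[h\mid x_{\le i},x_{>j}],\qquad 0\le i<j.$$

It starts at $P_jh$ and ends at $E_jh$. Apply (2) after fixing $u$, $x_{<i}$ and $x_{>j}$. It shows that each increment has norm at most $\lambda\|h\|$; the increment is zero if $i$ or $j$ is the level of $u$. The increments are orthogonal, so $\|E_jP_{j-1}-P_j\|\le\sqrt d\,\lambda$. Now (9) follows from

$$E_d\cdots E_1-P_d=\sum_{j=1}^dE_d\cdots E_{j+1}\,(E_jP_{j-1}-P_j).$$

Put $\beta=1/(2dK)$ and $\alpha=\beta^{2d}/(4d^3)$. Define $A_0=A$ and

$$A_j=A_{j-1}\cap\{E_j\mathbf 1_{A_{j-1}}\ge\beta\}.$$

The function $h=E_j\mathbf 1_{A_{j-1}}$ does not depend on position $j$ and vanishes outside $A^+$. Therefore

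$$\mu_u(A_{j-1}\setminus A_j)=\mathbb E\big[h\,\mathbf 1_{h<\beta}\big]\le\beta\,\mu_u(A^+).\tag{10}$$

By induction, $E_d\cdots E_1\mathbf 1_A\ge\beta^d\mathbf 1_{A_d}$. Taking squared norms and using (9) with $\lambda\le\alpha$, we get

$$\beta^{2d}\mu_u(A_d)\le\mu_u(A)^2+d^3\lambda^2\mu_u(A)\le\tfrac12\beta^{2d}\mu_u(A).$$

So at least half of the measure of $A$ is removed in the $d$ steps. Summing (10) gives

$$\tfrac12\,\mu_u(A)\le d\beta\,\mu_u(A^+)=\frac{\mu_u(A^+)}{2K}.\qquad∎$$
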